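\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\K{\mathbb K}
\def\F{\mathcal F}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\cC{\mathcal C}
\def\Y{\mathcal Y}
\def\O{\mathcal O}
\def\Sn{\mathfrak S_n}
\def\uL{\underline{\Lambda}}
\def\HH{\mathrm{HH}}
\def\Hom{\mathrm{Hom}}
\def\perf{\mathrm{perf}\,}
\def\Re{\mathrm{Re}\,}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Mirror symmetry for hyperk\"ahler manifolds]{Homological mirror symmetry for hyperk\"ahler manifolds of $K3^{[n]}$ and Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
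Let $X$ be a hyperk\"ahler manifold of $K3^{[n]}$ type, with a K\"ahler form in a primitive integral class of divisibility one and arbitrary degree. We prove homological mirror symmetry for $X$. Its split-closed derived Fukaya category, with generalized Lagrangians allowed as objects and signs twisted by a canonical class in $H^2(X;\Z/2)$, is the derived category of the Hilbert scheme of $n$ points on a mirror K3 surface. We prove the corresponding statement for manifolds of generalized Kummer type, where the mirror is an explicit orbifold. These appear to be the first cases of homological mirror symmetry for compact irreducible hyperk\"ahler manifolds of complex dimension greater than two. After a hyperk\"ahler rotation, nested Hilbert schemes become unobstructed Lagrangian correspondences, and we show that they induce a McKay correspondence for Fukaya categories. Split-generation follows from Ganatra's automatic generation theorem, together with the fact that generation is transported by correspondences of non-zero degree.
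\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Result}
Ganatra's automatic generation theorem \cite{Ga} reduces Kontsevich's homological mirror symmetry (HMS) conjecture \cite{Ko} for a compact Calabi-Yau manifold to the construction of a full embedding of coherent sheaves into the Fukaya category. Such embeddings are known for tori \cite{PZ,AS}, for K3 surfaces \cite{Se,HK}, and for many hypersurfaces in toric varieties \cite{Sh,GHHPS}; see also \cite{BH} for toric degenerations. Up to finite covers, a compact K\"ahler Calabi-Yau manifold is a product of tori, strict Calabi-Yau manifolds, and irreducible hyperk\"ahler manifolds \cite{Be}. For the third class, mirror symmetry is understood at the level of Hodge theory \cite{Ve}. To our knowledge, however, no case of HMS has been proved for it in complex dimension greater than two.

This paper proves HMS in both known infinite series of hyperk\"ahler manifolds. A manifold $X$ is of \emph{$K3^{[n]}$ type} ($n\geq 2$) if it is a K\"ahler deformation of the Hilbert scheme of $n$ points on a K3 surface. It is of \emph{$\mathrm{Kum}_{n-1}$ type} ($n\geq 3$) if it is a K\"ahler deformation of the zero fiber of the summation map $S^{[n]}\to S$, for $S$ a complex $2$-torus. In either case the Beauville--Bogomolov lattice $H^2(X;\Z)$ is the orthogonal sum of a unimodular lattice and an even lattice of rank one. The radical of its mod $2$ reduction therefore contains a unique non-zero class
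\[
\delta\in H^2(X;\Z)/2\subset H^2(X;\Z/2).
\]
We say that $(X,\omega)$ is \emph{split polarized of degree $2e$} if $\omega$ is a K\"ahler form whose class is integral, has Beauville--Bogomolov square $2e$, and pairs to $1$ with some integral class. For every $n$ and $e$ such manifolds form a locally complete family of polarized varieties, of dimension $20$ in the first series and $4$ in the second. Double EPW sextics are the first example.

Let $\K$ be the Novikov field over $\C$, with variable $q$. We write $\F^\#(X)$ for the $\Z$-graded Fukaya category over $\K$ with background class $\delta$, extended by generalized Lagrangians in the sense of Wehrheim and Woodward (see \S\ref{sec:fuk}), and $\mathrm{perf}$ for split-closed pre-triangulated envelopes.

\begin{thm}\label{thm:K3n}
Let $(X,\omega)$ be split polarized of $K3^{[n]}$ type and degree $2e$. Let $Y$ be the K3 surface over $\K$ which is mirror \cite{HK} to a K3 surface with a primitive polarization of degree $2e$. Then there is a quasi-equivalence
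\[
\perf\F^\#(X)\simeq D^b\mathrm{Coh}(Y^{[n]}).
\]
\end{thm}

For the second series, let $Q=\{a\in\Z^n:\sum a_i=0\}$, and let $\mathbb T=\Hom(Q,\mathbb G_m)$ be the maximal torus of $PGL_n$. The inner product on $Q$ gives a lattice $q^Q\subset \mathbb T(\K)$. The quotient
\begin{equation}\label{eq:B}
B=\mathbb T/q^{Q}\times \mathbb T/q^{eQ}
\end{equation}
is an abelian variety over $\K$ with an action of the symmetric group $\Sn$.

\begin{thm}\label{thm:Kum}
Let $(X,\omega)$ be split polarized of $\mathrm{Kum}_{n-1}$ type and degree $2e$. Then there is a quasi-equivalence
\[
\perf\F^\#(X)\simeq D^b\mathrm{Coh}([B/\Sn]).
\]
\end{thm}

\begin{rem}
Using the maximal torus of $SL_n$ in \eqref{eq:B} would give the orbifold model of a generalized Kummer variety. Our mirror is its quotient by $\mu_n\times\mu_n$. This parallels the duality between $SL_n$ and $PGL_n$ Hitchin systems \cite{HT}, and Kim's construction of dual Lagrangian fibrations \cite{Ki}.
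\end{rem}

\begin{rem}[On the scope of the theorems]
Three restrictions should be kept in mind. First, we do not treat polarizations of higher divisibility. Second, our proof needs the background class $\delta$. This is the half-integral $B$-field at which a resolution is expected to agree with the corresponding orbifold \cite{As}, and we prove nothing for other $B$-fields. Third, our generators are generalized Lagrangians. The theorems give a full embedding of the Fukaya category of embedded Lagrangians into the derived category of the mirror, but we do not show that embedded Lagrangians alone split-generate. In Fukaya's framework \cite{Fu}, generalized Lagrangians are represented by immersed ones with bounding cochains; we will not need this.
\end{rem}

\subsection{A symplectic McKay correspondence}
The mechanism behind both theorems is a symplectic counterpart of the theorem of Bridgeland--King--Reid and Haiman \cite{BKR,Hai}. A holomorphic symplectic form $\sigma$ on a K3 surface $S$ induces one on $S^{[n]}$. We equip both manifolds with the \emph{real parts} of these forms.

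\begin{thm}\label{thm:mckay}
Let $(S,\sigma)$ be a K3 surface containing a smooth rational curve. Suppose that $\F(S)$ has a non-zero homologically smooth full subcategory. Then
\[
\perf\F^\#(S^{[n]})\simeq\perf\big(\F(S)^{\otimes n}\rtimes\Sn\big).
\]
\end{thm}

The real part of $\sigma$ is a K\"ahler form for a rotated complex structure, which is how Theorem \ref{thm:mckay} leads to Theorem \ref{thm:K3n}. For this form, the nested Hilbert scheme $S^{[k-1,k]}$ is a smooth Lagrangian correspondence from $S^{[k-1]}\times S$ to $S^{[k]}$. It is relatively spin for the classes $\delta$, and it bounds no holomorphic discs by an argument of Solomon and Verbitsky \cite{SV}. Adding points one at a time gives a functor $\Phi:\F(S^n)\to\F^\#(S^{[n]})$.

The main step is to show that $\Phi$ does not depend on the order in which points are added. We do this by allowing two seams of a holomorphic quilt to cross. The asymptotic condition at the crossing is a variety introduced by Negu\c{t} \cite{Ne}, whose smoothness makes the problem Fredholm. An energy argument then computes all morphism spaces in the image of $\Phi$.

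The correspondences are those of Nakajima \cite{Na}, and the crossings are modeled on Khovanov's graphical calculus for the Heisenberg algebra \cite{Kh}. Fukaya categories of open subsets of Hilbert schemes of affine surfaces, with K\"ahler forms, have been studied by different methods; see \cite{MS} and the references there.

We also obtain the ring isomorphism predicted in \cite{Ko}.

\begin{cor}\label{cor:QH}
For $X$ as in Theorem \ref{thm:K3n}, $\F^\#(X)$ is smooth and proper, and $\HH^*(\F^\#(X))\cong \mathrm{QH}^*(X)$ as graded $\K$-algebras.
\end{cor}

This isomorphism is constructed through the mirror. We do not compare it with the closed-open map.

\subsection{Overview}
In \S\ref{sec:fuk} we fix our Fukaya categories and state the results about them that we quote. No virtual techniques are involved. In \S\ref{sec:alg} we give a criterion for a functor to descend to an orbit category. In \S\ref{sec:geom} we construct the correspondences and crossings. Theorem \ref{thm:mckay} is proved in \S\ref{sec:proof}, and Theorems \ref{thm:K3n} and \ref{thm:Kum} are deduced in \S\ref{sec:app}. Appendix \ref{app} contains a short proof of Negu\c{t}'s smoothness result.

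\section{The Fukaya category and Lagrangian correspondences}\label{sec:fuk}

\subsection{Branes}
Each symplectic manifold $M$ below is closed and connected. It comes with a trivialization of its canonical bundle, which makes it graded and spin, and with a complex line bundle $\beta_M$. The background class is $w_2(\beta_M)$. A \emph{brane from $M$ to $M'$} consists of
\begin{itemize}
\item a closed, embedded, oriented, graded Lagrangian $\Lambda\subset M^-\times M'$;
\item a spin structure on $T\Lambda\oplus\beta_M\oplus\beta_{M'}$, and a finite rank local system defined over the valuation ring of $\K$;
\item tame almost complex structures $J,J'$ such that no non-constant $(-J)\oplus J'$-holomorphic disc has boundary on $\Lambda$, and no non-constant holomorphic sphere meets $\Lambda$.
\end{itemize}
Branes from a point to $M$ are the objects of the tautologically unobstructed Fukaya category $\F(M)$. A \emph{generalized brane} from $M$ to $M'$ is a finite composable sequence of branes, through arbitrary intermediate manifolds. We write $\Lambda^t$ for the transpose of $\Lambda$.

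\subsection{Quilts}
On each patch of a quilted surface we use a domain-dependent almost complex structure, equal to the prescribed ones along seams and boundaries, and a Hamiltonian perturbation. Solutions are weighted by $q^{\mathrm{area}}$. No bubbling can occur along a seam or boundary. For generic data, interior sphere bubbling has codimension two because $c_1=0$.

We use three standard constructions. The first two were written for monotone manifolds, where monotonicity serves to exclude bubbling and to make counts finite. Here the definition of a brane and the Novikov field take over these roles, as in \cite{AS}. We never shrink a strip, so we do not need the geometric composition theorem.

\begin{enumerate}
\item[(F1)] \cite{WW1,WW2} A cyclic sequence of branes has Floer cohomology groups. They are those of a pair of Lagrangians in the product of all the manifolds, obtained by folding. The intersection of this pair is the \emph{generalized intersection} of the sequence. Quilted surfaces define maps between these groups, invariant under deformation and compatible with gluing.

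\item[(F2)] \cite{WW3,MWW} Generalized branes from $M$ to $M'$ form an $A_\infty$ category $\F^\#(M,M')$. The category $\F^\#(M):=\F^\#(pt,M)$ contains $\F(M)$ as a full subcategory. There is an $A_\infty$ functor
\[
\F^\#(M,M')\to \mathrm{fun}(\F^\#(M),\F^\#(M')),\qquad \uL\mapsto\Phi_{\uL},
\]
independent of auxiliary data up to isomorphism. On objects, $\Phi_{\uL}(K)$ is the concatenation $(K,\uL)$. On cohomology, $\Phi_{\uL}$ is given by a strip with nested U-shaped seams, labeled by $\uL$, which run out along the outgoing end. A Floer cocycle from $\uL$ to $\uL'$ acts by insertion at a cylindrical end where the seams change labels.

\item[(F3)] (K\"unneth; see \cite{AS,GPS,Fu}) There is a full and faithful functor
\[
\kappa:\F(M_1)\otimes\dots\otimes\F(M_r)\to\perf\F(M_1\times\dots\times M_r)
\]
sending a tuple of branes to their product. It represents the multimodule counting $r$-tuples of strips whose lower boundaries have common punctures and whose upper boundaries have independent punctures. Permuting the factors only changes the auxiliary data. Hence $\kappa$ commutes with each permutation up to an isomorphism of functors.
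\end{enumerate}

\subsection{Automatic generation}
A category is \emph{(homologically) smooth} if its diagonal bimodule is perfect. This property is Morita invariant and is preserved by tensor products. The category $\F(M)$ is proper, and it has a weak Calabi-Yau structure of dimension $\frac12\dim_\R M$.

\begin{thm}[Ganatra \cite{Ga}]\label{thm:auto}
A non-zero smooth full subcategory $\A\subset\F(M)$ split-generates $\F(M)$, and $\HH^*(\A)\cong\mathrm{QH}^*(M)$.
\end{thm}

\section{Categorical structures}\label{sec:alg}

We replace $A_\infty$ categories by quasi-equivalent dg categories when convenient. Let a finite group $G$ act strictly on a dg category $\B$. Write $\B_g$ for the bimodule $(a,b)\mapsto\hom_\B(a,gb)$. The \emph{orbit category} $\B\rtimes G$ has the objects of $\B$ and morphism complexes $\bigoplus_g\hom_\B(a,gb)$. Its modules are the equivariant $\B$-modules, so up to Morita equivalence it is the homotopy colimit of the action. If $\B=D^b\mathrm{Coh}(Z)$ for a smooth projective $G$-variety $Z$, then $\perf(\B\rtimes G)\simeq D^b\mathrm{Coh}([Z/G])$, since $\K$ has characteristic zero.

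The next lemma will allow us to avoid constructing higher homotopies geometrically.

\begin{lem}\label{lem:descent}
Let $\Psi:\B\to\cC$ be an $A_\infty$ functor to a split-closed pre-triangulated category. Suppose that:
\begin{enumerate}
\item there are isomorphisms of functors $\eta_g:\Psi g\to\Psi$ for which the maps
\[
\textstyle\sum_g\eta_g\circ\Psi:\ \bigoplus_g\hom_\B(a,gb)\to\hom_\cC(\Psi a,\Psi b)
\]
are quasi-isomorphisms;
\item $\bigoplus_g\HH^i(\B,\B_g)$ vanishes for $i<0$ and is one-dimensional for $i=0$;
\item there are a $G$-equivariant object $b$ of $H^0\B$ and an object $P$ of $\cC$ such that $H^0\hom_\cC(\Psi b,P)$ is one-dimensional.
\end{enumerate}
Then $\Psi$ extends to a full and faithful functor $\B\rtimes G\to\cC$.
\end{lem}

\begin{proof}
The endomorphisms of $\Psi$ are the Hochschild cochains of $\B$ with values in $\hom_\cC(\Psi-,\Psi-)$. By (1) and (2), they have no cohomology in negative degrees and only scalars in degree zero. By To\"en's description of mapping spaces \cite{To}, the component $\mathcal Z$ of $\Psi$ in the space of functors $\B\to\cC$ is a $K(\K^\times,1)$. It is preserved by $G$, again by (1).

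Thus the homotopy orbit space $\mathcal Z_{hG}$ is aspherical. Its fundamental group is the central extension
\[
1\to\K^\times\to\widetilde G\to G\to1
\]
consisting of pairs $(g,\eta)$ with $\eta:\Psi g\to\Psi$ an isomorphism. A splitting of this extension gives a homotopy fixed point in $\mathcal Z$.

Let $\lambda_g:b\to gb$ be the equivariant structure. The group $\widetilde G$ acts on the line $H^0\hom_\cC(\Psi b,P)$, with $(g,\eta)$ acting by precomposition with $\eta_b\circ\Psi(\lambda_g)$. The resulting character is the identity on $\K^\times$, so the extension splits. A homotopy fixed point is an extension of $\Psi$ to $\B\rtimes G$. On cohomology this extension acts by the map in (1), with each $\eta_g$ multiplied by a non-zero scalar. It is therefore full and faithful.
\end{proof}

\begin{lem}\label{lem:HH}
Let $\A$ be smooth, proper, and weakly Calabi-Yau of dimension $2$, with $\HH^{<0}(\A)=0$ and $\HH^0(\A)=\K$. Then the action of $\Sn$ on $\B=\A^{\otimes n}$ satisfies condition (2) of Lemma \ref{lem:descent}.
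\end{lem}

\begin{proof}
For a smooth and proper category which is weakly Calabi-Yau of dimension $m$, Hochschild cochains with coefficients in any bimodule are Hochschild chains shifted by $[-m]$. The Hochschild chains of $\B_g$ form a tensor product indexed by the cycles of $g$. Each factor is a cyclic tensor product of copies of the diagonal bimodule of $\A$, so it computes $\HH_*(\A)$. If $g$ has $c$ cycles, we obtain
\[
\HH^*(\B,\B_g)\cong\HH^*(\A)^{\otimes c}[-2(n-c)].\qedhere
\]
\end{proof}

\section{Geometric structures}\label{sec:geom}

\subsection{Generation along correspondences}
The first lemma combines Theorem \ref{thm:auto} with an argument of Abouzaid and Smith \cite{AS}.

\begin{lem}\label{lem:resolve}
Suppose that $M$ has a tame almost complex structure without non-constant spheres, and that $\F(M)$ is non-zero and smooth. Then $\F(M)$ split-generates $\F^\#(M)$.
\end{lem}

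\begin{proof}
By (F3), the product branes $L\times L'$ form a smooth subcategory of $\F(M^-\times M)$. By Theorem \ref{thm:auto} they split-generate the diagonal brane $\Delta$. Fix $K\in\F^\#(M)$ and apply the functor $N\mapsto(K,N)$ from (F2). It sends $\Delta$ to an object isomorphic to $K$, since a diagonal seam can be erased. It sends $L\times L'$ to a finite sum of shifts of $L'$, since a product seam disconnects the quilt.
\end{proof}

The second lemma computes what is called the quantum dimension of a defect in topological field theory (compare \cite{CR}).

\begin{lem}\label{lem:dominant}
Let $\Lambda$ be a connected brane from $M$ to $M'$ with trivial rank one local system. Suppose that $\dim M=\dim M'$ and that the projection $\Lambda\to M'$ has degree $D\neq0$. If a collection of objects split-generates $\F^\#(M)$, then its image under $\Phi_\Lambda$ split-generates $\F^\#(M')$.
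\end{lem}

\begin{proof}
Let $K\in\F^\#(M')$, and put $K_1=(K,\Lambda^t)$ and $K_2=\Phi_\Lambda(K_1)$. It suffices to show that $K$ is a summand of a shift of $K_2$. Up to shift, the groups $HF^*(K,K_2)$, $HF^*(K_2,K)$ and $HF^*(K_1,K_1)$ belong to the same cyclic sequence. Let $u:K\to K_2$ and $c:K_2\to K$ correspond to the identity of $K_1$.

By gluing, $c\circ u$ is defined by the quilt for the identity of $K$, with one extra circular seam in the $M'$ patch enclosing a disc labeled by $M$. Stretch the neck around this circle. We find that $c\circ u$ is the action on $\mathrm{id}_K$ of a class in $\mathrm{QH}^*(M')$. This class counts spheres with one hemisphere in $M$ and the other in $M'$, evaluated at the pole of the latter. Such spheres fold to discs with boundary on $\Lambda$. For the prescribed almost complex structures they are all constant, and they form a regular moduli space identified with $\Lambda$. Hence the class is $\pm D\cdot1$, and $c\circ u$ is invertible.
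\end{proof}

\subsection{Holomorphic Lagrangians}\label{sec:hol}
Let $(M,I,\sigma)$ be a compact holomorphic symplectic manifold with a hyperk\"ahler structure $(I,J,K)$ such that $\sigma=\omega_J+i\omega_K$. We use the symplectic form $\omega=\Re\sigma$. It tames
\[
J_\theta=J\cos\theta+K\sin\theta,\qquad|\theta|<\pi/2.
\]
This class of manifolds is closed under products and under $\sigma\mapsto-\sigma$, which replaces $J_\theta$ by $-J_\theta$. The next lemma therefore applies to quilts, after folding.

\begin{lem}[Solomon--Verbitsky \cite{SV}]\label{lem:SV}
Fix finitely many closed holomorphic Lagrangians in $M$. For all but countably many $\theta$, the following $J_\theta$-holomorphic maps are constant: spheres, discs with boundary on one of the Lagrangians, and finite energy strips between two of them that intersect cleanly.
\end{lem}

\begin{proof}
For such a map $u$ we have $\int u^*\sigma=e^{i\theta}\mathrm{area}(u)$. The integral depends only on the relative homotopy class of $u$, so it takes countably many values.
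\end{proof}

Only finitely many holomorphic Lagrangians will need this lemma, and we fix one $\theta$ that works for all of them. If two of them are branes and intersect cleanly in a connected manifold, their Floer cohomology is the cohomology of the intersection, shifted and twisted by a local system \cite{Po,SV}.

The complex symplectic group is simply connected. Hence $M$ is canonically graded and spin, and these structures are preserved by local biholomorphisms preserving $\sigma$. Let $f:U\to M'$ be such a map, defined on an open subset $U\subset M$, with an identification $f^*\beta_{M'}\cong\beta_M$. Its graph inherits a grading and a relative spin structure from the diagonal. We call these \emph{standard}. They are compatible with composition of maps.

\subsection{Nested Hilbert schemes}
From now on $(S,\sigma)$ is a K3 surface or a complex $2$-torus, $n\geq2$, and $G=\Sn$. Hilbert schemes are understood as Douady spaces if $S$ is not projective. For $0\le k\le n$, we write points of $S^{[k]}\times S^{n-k}$ as $(Z;x_{k+1},\dots,x_n)$. Define
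\[
M_k=\begin{cases}S^{[k]}\times S^{n-k}&\text{if $S$ is a K3 surface,}\\
\text{the zero fiber of the summation map }S^{[k]}\times S^{n-k}\to S&\text{if $S$ is a torus.}\end{cases}
\]
The group $G$ acts on $M_0$, and $M_n$ is the Hilbert scheme or the generalized Kummer variety. We take $\beta_{M_k}=\det\O^{[k]}$, where $\O^{[k]}$ is the bundle with fiber $H^0(\O_Z)$.

Each $M_k$ is a manifold of the kind considered in \S\ref{sec:hol}. For a K3 surface this follows from \cite{Be} and Yau's theorem, using a product metric. For a torus, $S^{[k]}$ is a free quotient of the product of $S$ with a generalized Kummer variety, and we descend an invariant product hyperk\"ahler metric. The summation map is then holomorphic for all three complex structures, so $M_k$ is a hyperk\"ahler submanifold.

For $1\le k\le n$, let $\Lambda_k\subset M_{k-1}^-\times M_k$ consist of the pairs
\[
\big((Z;x_k,\dots,x_n),\ (Z';x_{k+1},\dots,x_n)\big)
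\]
such that $Z\subset Z'$ with \emph{residual point} $x_k$, meaning that $\ker(\O_{Z'}\to\O_Z)$ is supported at $x_k$. Over the open set $U_k=\{x_k\notin Z\}\subset M_{k-1}$, this is the graph of the local biholomorphism $f_k$ which adds $x_k$ to $Z$. The map $f_k$ preserves $\sigma$, and $f_k^*\O^{[k]}=\O^{[k-1]}\oplus\O$.

\begin{lem}\label{lem:nested}
$\Lambda_k$ is a smooth connected holomorphic Lagrangian, and $\Lambda_k\to M_k$ has degree $k$. The standard grading and relative spin structure on the graph of $f_k$ extend to $\Lambda_k$, uniquely up to isomorphism.
\end{lem}

\begin{proof}
We use the following facts from \cite{ES,Le}. The nested Hilbert scheme $S^{[k-1,k]}$ is smooth. It is the blow-up of $S^{[k-1]}\times S$ along the universal subscheme, and the fibers of this blow-up are projective spaces. If $E$ is the exceptional divisor, then the relative canonical bundle is $\O(E)$, and
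\[
0\to\O(-E)\to\O^{[k]}\to\O^{[k-1]}\to0
\]
is exact. In the torus case, the summation map on $S^{[k-1,k]}\times S^{n-k}$ is a submersion, as one sees by translating all points simultaneously. So in both cases $\Lambda_k$ is smooth and connected, and
\[
w_2(\Lambda_k)=[E]=w_2(\beta_{M_{k-1}})+w_2(\beta_{M_k}).
\]
It contains the graph of $f_k$ as a dense open set, so it is Lagrangian. A reduced $Z'$ has $k$ preimages.

The complement of $U_k$ in $M_{k-1}$ has complex codimension two. Thus the composition $\pi_1(U_k)\to\pi_1(\Lambda_k)\to\pi_1(M_{k-1})$ is an isomorphism. The first map is surjective, hence it too is an isomorphism. It follows that the Maslov class of $\Lambda_k$ vanishes. It also follows that restriction to $U_k$ is a bijection on gradings and on isomorphism classes of relative spin structures.
\end{proof}

With the almost complex structures $J_\theta$ and the trivial local system, each $\Lambda_k$ is a brane. Put
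\[
\uL=(\Lambda_1,\dots,\Lambda_n),\qquad\Phi=\Phi_{\uL}:\F(M_0)\to\F^\#(M_n).
\]

\subsection{Crossing two seams}\label{sec:cross}
Fix $2\le k\le n$ and let $s\in G$ be the transposition $(k-1,k)$. It acts on $M_0,\dots,M_{k-2}$ by exchanging $x_{k-1}$ and $x_k$, and it preserves the branes $\Lambda_1,\dots,\Lambda_{k-2}$. Let $\uL^s$ be obtained from $\uL$ by replacing $\Lambda_{k-1}$ with $\Lambda^s_{k-1}=(s\times\mathrm{id})\Lambda_{k-1}$. Applying $s$ to the patches labeled $M_0,\dots,M_{k-2}$ identifies the quilts defining $\Phi_{\uL^s}$ with those defining $\Phi\circ s$. Therefore
\begin{equation}\label{eq:relabel}
\Phi_{\uL^s}\cong\Phi\circ s.
\end{equation}

Consider the generalized intersection of the two sequences $(\Lambda_{k-1},\Lambda_k)$ and $(\Lambda^s_{k-1},\Lambda_k)$ from $M_{k-2}$ to $M_k$. Apart from the coordinates $x_{k+1},\dots,x_n$, it parametrizes pairs of flags
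\begin{equation}\label{eq:square}
Z_-\subset Z\subset Z_+,\qquad Z_-\subset Z'\subset Z_+
\end{equation}
of lengths $k-2,k-1,k$. The residual points of the first flag are $(x_{k-1},x_k)$, and those of the second are $(x_k,x_{k-1})$.

\begin{prop}[Negu\c{t} \cite{Ne}]\label{prop:negut}
The space of diagrams \eqref{eq:square}, with its scheme structure as a fiber product, is smooth.
\end{prop}

A proof is given in Appendix \ref{app}. In the torus case we again pass to a fiber of a submersion. Smoothness of the scheme-theoretic intersection says exactly that the generalized intersection is clean.

Let $\Y^\circ$ be the open subset on which $x_{k-1}$ and $x_k$ are distinct and lie outside $Z_-$. It is identified with the complement of a codimension two analytic subset of $M_{k-2}$, so it is connected. Let $\Y$ be the component containing it. Then $\pi_1(\Y^\circ)\to\pi_1(\Y)$ is surjective.

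Take the quilted plane with $n$ parallel seams which defines the identity of $\uL$, and make the seams numbered $k-1$ and $k$ cross once, at right angles. Label the seams by $\uL^s$ before the crossing and by $\uL$ after it. The four quadrants at the crossing carry the labels $M_{k-2},M_{k-1},M_k,M_{k-1}$. Near the crossing we use $J_\theta$ and no Hamiltonian term. We require solutions to converge at the crossing to an unspecified point of $\Y$. After folding, the crossing is a strip-like end at a clean Lagrangian intersection, so this is a Fredholm problem. It has two further properties.
\begin{itemize}
\item \emph{No breaking occurs at the crossing.} A broken component would be a non-constant strip of the kind excluded by Lemma \ref{lem:SV}.
\item \emph{The crossing has degree zero, and the moduli spaces can be coherently oriented.} The end contributes a degree shift and an orientation local system on $\Y$. Both are determined by the tangent spaces and brane data along $\Y$. Over $\Y^\circ$, the four seams are standard graphs and $f_kf_{k-1}s=f_kf_{k-1}$. The two resulting identifications of the bundles $\beta$ differ by the constant $-1$, which is homotopic to the identity. So over $\Y^\circ$ these data are isomorphic to those of four diagonal seams, for which the shift is zero and the local system is trivial. The local system is then trivial on $\Y$, by surjectivity on $\pi_1$.
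\end{itemize}
Counting rigid solutions therefore defines a degree zero cocycle from $\uL^s$ to $\uL$. The deformation and gluing arguments of (F1) apply to quilts containing a crossing, provided the data near it are kept fixed. By (F2) and \eqref{eq:relabel}, we obtain a natural transformation
\[
\eta_s:\Phi\circ s\to\Phi.
\]

\subsection{A Lagrangian projective space}
Suppose that $S$ contains a curve $C$ which is smooth and rational in the K3 case, and is an elliptic subgroup in the torus case. Put
\[
T=C^n\cap M_0,\qquad P=C^{[n]}\cap M_n.
\]
These are holomorphic Lagrangians. In the K3 case $T=(\C P^1)^n$ and $P=\C P^n$. In the torus case $T$ is a torus and $P=\C P^{n-1}$.

\begin{lem}\label{lem:test}
$P$ is a brane. Fix a grading and a spin structure on $T$. There is a unique rank one local system on $T$ for which $HF^*(\Phi T,P)\neq0$, and for it $HF^*(\Phi T,P)\cong H^*(T;\K)$ up to shift.
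\end{lem}

\begin{proof}
The cotangent bundle of $C^{[n]}$ is the tautological bundle $K_C^{[n]}$. Since $K_C$ is a square, $\det K_C^{[n]}$ differs from $\det\O^{[n]}$ by a square. In the torus case $P\subset C^{[n]}$ has trivial normal bundle. So $P$ is relatively spin. It is simply connected, hence gradable, and Lemma \ref{lem:SV} excludes discs.

The generalized intersection of $\Phi T$ and $P$ is the scheme of complete flags of divisors $Z_1\subset\dots\subset Z_n$ on $C$ with $Z_n\in P$. Taking residual points identifies this scheme with $T$. The intersection is therefore clean, and $HF^*(\Phi T,P)$ is the cohomology of $T$ with coefficients in a rank one local system. Exactly one choice of local system on the brane $T$ makes these coefficients trivial. In the K3 case there is no other choice, and on a torus a non-trivial rank one local system is acyclic.
\end{proof}

\section{Proof of Main Results}\label{sec:proof}

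For each $g\in G$, choose a word in the adjacent transpositions representing $g$. Composing the transformations $\eta_s$ along this word gives $\eta_g:\Phi\circ g\to\Phi$.

\begin{prop}\label{prop:mackey}
Each $\eta_g$ is an isomorphism of functors. For all $L,L'\in\F(M_0)$, the map
\begin{equation}\label{eq:mackey}
\sum_g\eta_g\circ\Phi:\ \bigoplus_{g\in G}HF^*(L,gL')\longrightarrow HF^*(\Phi L,\Phi L')
\end{equation}
is an isomorphism.
\end{prop}

\begin{proof}
\emph{Step 1: generators.} By naturality, we may move $L$ and $L'$ by Hamiltonian isotopies. The locus $D\subset M_0$ where two coordinates agree is a finite union of submanifolds of real codimension four. Make $L$ transverse to them. Then make $L'$ transverse to each $g^{-1}L$ and disjoint from each $g^{-1}(L\cap D)$, which is possible for dimension reasons.

A generalized intersection point of $\Phi L$ and $\Phi L'$ consists of $x\in L$, $x'\in L'$, and two complete flags of subschemes of $S$. The flags have residual points $x$ and $x'$ respectively, and they have the same top member. Hence $x=gx'$ for some $g$, and our choices force $x\notin D$. Consequently $g$ is unique, and both flags are reduced and determined by $(x,x')$. Near this point every $\Lambda_k$ is the graph of $f_k$, so the intersection is transverse. The generalized intersection is therefore the finite set
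\begin{equation}\label{eq:gens}
\{(x,g^{-1}x): g\in G,\ x\in L\cap gL'\}.
\end{equation}
Since our gradings are standard, $(x,g^{-1}x)$ has the same degree as $x$. All of this also holds with $L'$ replaced by any of its $G$-translates.

\emph{Step 2: leading terms.} We examine two quilted strips:
\begin{enumerate}
\item[(A)] the one defining $\Phi:CF^*(L,L')\to CF^*(\Phi L,\Phi L')$;
\item[(B)] the Floer strip for the pair $(\Phi L,\Phi L')$, with one crossing inserted among the seams on the side of $L'$.
\end{enumerate}
By gluing, (B) induces composition with $\eta_s$, as a map $HF^*(\Phi L,\Phi(sL'))\to HF^*(\Phi L,\Phi L')$.

First set all Hamiltonian terms to zero. By Step 1, the constant solutions are as follows. For (A), there is one for each $x\in L\cap L'$, with output $(x,x)$. For (B), there is one for each input $(x,x')$, with output $(x,sx')$; its value at the crossing lies in $\Y^\circ$.

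These solutions are regular. Indeed, the differentials of the maps $f_k$ and $s$ identify the tangent spaces in all patches with one symplectic vector space $W$. The linearized seam conditions become the diagonal of $W$, the boundary conditions are two transverse Lagrangian subspaces, and the limit at the crossing ranges over all of $W$. An element of the kernel has zero energy by Stokes' theorem, so it vanishes. To compute the index, deform the complex structures on the patches to a single constant one on $W$. The seams and the crossing then become removable singularities. What remains is the operator of a constant strip at a transverse intersection point, which has index zero.

By Gromov compactness, all other solutions have area at least some $\hbar>0$. Now choose a small regular perturbation. Each constant solution persists as a unique solution with area as close to zero as we wish. Every other solution has area at least $\hbar/2$. Up to signs and arbitrarily small powers of $q$, the chain maps are therefore
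\[
\text{(A)}\quad x\mapsto(x,x)+O(q^{\hbar/2}),\qquad\qquad
\text{(B)}\quad (x,x')\mapsto(x,sx')+O(q^{\hbar/2}).
\]
The leading terms act as the identity on the fibers of the local systems.

\emph{Step 3: conclusion.} The leading term of (B) is a bijection of generators. So composition with $\eta_s$ induces an isomorphism on $HF^*(\Phi L,-)$ for every $L$. By the Yoneda lemma in the full subcategory on the image of $\Phi$, each component of $\eta_s$ is an isomorphism. Hence $\eta_s$ is an isomorphism of functors, and so is each $\eta_g$.

The $g$-th summand of \eqref{eq:mackey} is induced by one map of type (A) followed by finitely many of type (B). Its leading term is $x\mapsto(x,g^{-1}x)$. By \eqref{eq:gens}, the sum of these leading terms is a bijection of generators. Thus \eqref{eq:mackey} is induced by an isomorphism of chain complexes.
\end{proof}

We can now treat K3 surfaces and tori simultaneously.

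\begin{thm}\label{thm:general}
Suppose that $S$ contains a curve $C$ as in Lemma \ref{lem:test}. Let $\B$ be a smooth dg category with a strict $G$-action, and let $\kappa:\B\to\perf\F(M_0)$ be a Morita equivalence. Suppose that:
\begin{enumerate}
\item[(a)] $\kappa\circ g\cong g\circ\kappa$ for each $g\in G$;
\item[(b)] $\B$ satisfies condition (2) of Lemma \ref{lem:descent};
\item[(c)] the brane $T$, with the local system of Lemma \ref{lem:test}, is isomorphic to $\kappa(b)$ for a $G$-equivariant object $b$ of $H^0\B$.
\end{enumerate}
Then $\perf(\B\rtimes G)\simeq\perf\F^\#(M_n)$.
\end{thm}

\begin{proof}
We apply Lemma \ref{lem:descent} to $\Psi=\Phi\circ\kappa$. The conclusion of Proposition \ref{prop:mackey} passes to cones and summands, so together with (a) it gives condition (1). Condition (2) is (b). Condition (3) follows from (c) and Lemma \ref{lem:test}, after shifting $P$ so that $H^0(T)$ lies in degree zero. Hence $\Psi$ extends to a full and faithful functor $\B\rtimes G\to\perf\F^\#(M_n)$.

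The category $\F(M_0)$ is smooth and non-zero, so it split-generates $\F^\#(M_0)$ by Lemma \ref{lem:resolve}. By Lemma \ref{lem:nested}, we may apply Lemma \ref{lem:dominant} to $\Lambda_1,\dots,\Lambda_n$ in turn. Thus the image of $\Psi$ split-generates $\F^\#(M_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mckay}]
By Theorem \ref{thm:auto}, $\A=\F(S)$ is smooth and $\HH^*(\A)\cong H^*(S;\K)$. Let $\B=\A^{\otimes n}$, and let $\kappa$ be the K\"unneth functor. Its image is smooth, so $\kappa$ is a Morita equivalence by Theorem \ref{thm:auto} for $S^n$. Hypothesis (a) of Theorem \ref{thm:general} is part of (F3), and (b) is Lemma \ref{lem:HH}. For (c), take $b=C^{\otimes n}$.
\end{proof}

\section{Applications to mirror symmetry}\label{sec:app}

We first explain how split polarized manifolds arise from \S\ref{sec:geom}. Suppose that $[\Re\sigma]\in H^2(S;\R)$ is a primitive integral class of square $2e$, and take $n\ge3$ if $S$ is a torus. There is an orthogonal decomposition \cite{Be}
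\[
H^2(M_n;\Z)=H^2(S;\Z)\oplus\Z\,c_1(\O^{[n]}),
\]
under which the class of the symplectic form on $M_n$ corresponds to $[\Re\sigma]$. The form itself is K\"ahler for the complex structure $J$, which is joined to $I$ by the twistor family. So $(M_n,J,\Re\sigma)$ is split polarized of degree $2e$, and its background class is $\delta$.

For fixed $n$ and $e$, the moduli space of polarized manifolds of divisibility one is connected, by \cite{Ap} for $K3^{[n]}$ type and by \cite{On} for Kummer type. By Moser's theorem, every split polarized $(X,\omega)$ of the given type and degree is symplectomorphic to $M_n$. Parallel transport preserves the Beauville--Bogomolov form, and hence $\delta$. It therefore suffices to treat one surface $S$ for each $e$.

\subsection{Manifolds of $K3^{[n]}$ type}
We use the theorem of Hacking and Keating \cite{HK}, which extends Seidel's theorem for the quartic \cite{Se}. After extending scalars from $\C((q))$ to $\K$, it gives the following. \emph{If $S$ is a K3 surface with an integral K\"ahler form, then a full subcategory of $\F(S)$ is Morita equivalent to $D^b\mathrm{Coh}(Y)$, for a smooth projective K3 surface $Y$ over $\K$.}

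\begin{proof}[Proof of Theorem \ref{thm:K3n}]
In the K3 lattice, choose a primitive vector $h$ of square $2e$ and a vector $r\perp h$ of square $-2$. Choose a real vector $h'$ of square $2e$ orthogonal to both. By surjectivity of the period map, there is a K3 surface $(S,\sigma)$ with $[\sigma]=h+ih'$. One of $\pm r$ is effective, so $S$ contains an irreducible curve of negative square, which is a smooth rational curve.

The form $\Re\sigma$ is K\"ahler for a rotated complex structure on $S$, and its class is $h$. By \cite{HK} and Theorem \ref{thm:auto}, $\perf\F(S)\simeq D^b\mathrm{Coh}(Y)$. Now Theorem \ref{thm:mckay} gives
\[
\perf\F^\#(X)\simeq\perf\F^\#(S^{[n]})\simeq D^b\mathrm{Coh}([Y^n/\Sn]).
\]
By \cite{BKR,Hai}, the last category is equivalent to $D^b\mathrm{Coh}(Y^{[n]})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:QH}]
Smoothness, properness and Hochschild cohomology are Morita invariant. By \cite{CV}, $\HH^*(Y^{[n]})$ is isomorphic as a graded algebra to the cohomology of polyvector fields on $Y^{[n]}$. The holomorphic symplectic form identifies this with $\bigoplus_{i,j} H^j(Y^{[n]},\Omega^i)$.

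Choose a field isomorphism $\K\cong\C$. By the Hodge decomposition, this algebra is the singular cohomology of the complex manifold $Y^{[n]}$, which is diffeomorphic to $X$. Finally, $X$ has no non-constant $J_\theta$-holomorphic spheres, so its quantum product is the cup product.
\end{proof}

\subsection{Manifolds of Kummer type}
Here the input is HMS for the $2$-torus \cite{PZ,AS}, in the following form (see also \cite{Hau}). \emph{For $\R^2/\Z^2$ with the form $a\,dp\wedge dt$, there is an equivalence $\perf\F\simeq D^b\mathrm{Coh}(\mathbb G_m/q^{a\Z})$. With suitable orientation conventions, it can be normalized so that the section $\{t=0\}$ goes to $\O$, and the fiber over $p$ with holonomy $\rho$ goes to the skyscraper sheaf at $\rho q^{ap}$.} We give all linear Lagrangian tori their translation-invariant spin structures.

\begin{proof}[Proof of Theorem \ref{thm:Kum}]
Let $S=\R^4/\Z^4$, with real coordinates $p_1,p_2,t_1,t_2$ and complex coordinates $w=p_1-iep_2$ and $z=t_1+it_2$. For $\sigma=dw\wedge dz$, the form
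\[
\Re\sigma=dp_1\wedge dt_1+e\,dp_2\wedge dt_2
\]
has a primitive class of square $2e$. Let $C=\{w=0\}$.

Put $N=Q\oplus Q$. Let $\gamma$ be the bilinear form on $N$ given by the inner product on the first summand and by $e$ times the inner product on the second. Then $M_0=N_\R/N\times N_\R/N$, with coordinates $(p,t)$ and symplectic form $\gamma(dp\wedge dt)$.

Choose bases for the $p$ and $t$ lattices that put $\gamma$ in Smith normal form. They exhibit $M_0$ as a product of symplectic $2$-tori, compatibly with the fibration $p$ and the section $\{t=0\}$. The product of the mirror elliptic curves is
\[
\Hom(N,\mathbb G_m)/q^{\gamma(N,-)}=B.
\]
By (F3) and Theorem \ref{thm:auto}, we obtain an equivalence $\kappa:D^b\mathrm{Coh}(B)\to\perf\F(M_0)$. It sends $\O_B$ to $\{t=0\}$. It sends the skyscraper sheaf at $\rho q^{\gamma(p,-)}$ to the fiber over $p$ with holonomy $\rho$.

We check the hypotheses of Theorem \ref{thm:general}. An element $g\in G$ preserves the section, and it acts linearly on the pairs $(p,\rho)$. It preserves the gradings of the section and the fibers, since they are holomorphic Lagrangians and $g$ preserves $\sigma$. Thus $\kappa^{-1}g\kappa$ fixes $\O_B$ and sends each $\O_y$ to $\O_{gy}$. An equivalence preserving skyscraper sheaves is the composition of an automorphism and a twist by a line bundle \cite[Cor.~5.23]{Hu}. So $\kappa^{-1}g\kappa\cong g_*$, which proves (a).

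The groups in (b) are Ext groups on $B\times B$ between the structure sheaves of the diagonal and of the graphs of the elements of $G$. They vanish in negative degrees. In degree zero only $g=1$ contributes, because $G$ acts faithfully on $B$.

Finally, $T$ is the fiber over $p=0$ with a rank one local system, so it corresponds up to shift to a skyscraper sheaf $\O_y$. By Proposition \ref{prop:mackey}, $\Phi(gT)\cong\Phi T$. The uniqueness in Lemma \ref{lem:test} then shows that the local system is $G$-invariant. So $y$ is a fixed point and $\O_y$ is equivariant, which proves (c).

Theorem \ref{thm:general} now gives $\perf\F^\#(M_n)\simeq D^b\mathrm{Coh}([B/\Sn])$.
\end{proof}

\appendix
\section{Smoothness of the crossing locus}\label{app}

For completeness we prove Proposition \ref{prop:negut}, which Negu\c{t} established by a tangent space computation. Our argument uses the description of Hilbert schemes by matrices \cite{Na}.

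The statement is local near the support of $Z_+$, so we may take $S=\C^2$. Then $Z_+$ is given, up to $GL(V)$, by commuting endomorphisms $A_1,A_2$ of $V=\C^k$ and a cyclic vector $v$. The subscheme $Z_-$ corresponds to an invariant plane $\Pi\subset V$, and $Z,Z'$ correspond to invariant lines $\ell,\ell'\subset\Pi$.

One of the two conditions on residual points says that each $A_i$ acts by the same scalar on $\ell$ and on $\Pi/\ell'$. The other follows from it by taking traces on $\Pi$. Over any base scheme, these conditions together with the invariance of the lines are equivalent to
\[
A_i|_\Pi\in\mathfrak a_{\ell,\ell'}:=\C\cdot\mathrm{id}\oplus\Hom(\Pi/\ell,\ell').
\]
The spaces $\mathfrak a_{\ell,\ell'}$ are commutative subalgebras of $\mathrm{End}(\Pi)$. They form a rank two subbundle over $\mathbb P(\Pi)\times\mathbb P(\Pi)$.

Fix $\Pi$. Let $\mathcal W$ be the variety of tuples $(\ell,\ell',A_1,A_2,v,j)$ such that each $A_i$ preserves $\Pi$ and restricts to an element of $\mathfrak a_{\ell,\ell'}$, the vector $v$ is cyclic, and $j\in(V/\Pi)^*$. We do not require $A_1$ and $A_2$ to commute. Thus $\mathcal W$ is open in a vector bundle over $\mathbb P(\Pi)\times\mathbb P(\Pi)$, and is smooth. Consider
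\[
\mu:\mathcal W\to\Hom(V/\Pi,V),\qquad\mu=[A_1,A_2]+v\otimes j.
\]

We claim that $\mu$ is a submersion. Suppose that $\xi\in\Hom(V,V/\Pi)$ annihilates the image of $d\mu$ under the trace pairing. Varying $j$ gives $\xi(v)=0$. Varying $A_1$ by elements of $\Hom(V/\Pi,V)$ gives $\xi A_2=\bar A_2\xi$, where $\bar A_2$ is the induced map on $V/\Pi$. Similarly $\xi A_1=\bar A_1\xi$. So $\ker\xi$ is an invariant subspace containing $v$, and $\xi=0$.

Hence $\mu^{-1}(0)$ is smooth, and in particular reduced. If $[A_1,A_2]+v\otimes j=0$ and $v$ is cyclic, then $j=0$ by \cite[Prop.~2.8]{Na}. Since $\mu^{-1}(0)$ is reduced, it coincides as a scheme with $\{j=0,\ [A_1,A_2]=0\}$. This scheme is a principal bundle over the space of diagrams \eqref{eq:square}, for the stabilizer of $\Pi$ in $GL(V)$. The space of diagrams is therefore smooth. \qed

\end{document}
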